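# Uniqueness and branching for the generalized Hamiltonian gradient flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** Strict singular characteristics continue the classical characteristics of a convex Hamilton–Jacobi equation inside its shocks. We determine when they are forward unique. For stationary equations, including contact equations, uniqueness holds in dimension at most three and fails in every higher dimension. For $u_t+H(D_xu)=0$ on $\mathbb R^n$, it holds for all smooth initial data if and only if $n\le2$ or $H$ is quadratic. The same condition characterizes locally uniform convergence of the viscous particle flows. We also prove, in every dimension, that a strict characteristic never leaves the singular set. Finally, among smooth strongly convex norms in dimension at least three, only Euclidean norms give unique gradient curves for all convex functions.

## 1. Introduction

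### 1.1 Setting

We consider the equations
$$u_t+H(t,x,D_xu,u)=0\quad\text{in an open subset of }\mathbb R^{1+n},\tag{E}$$
$$H(x,Du,u)=0\quad\text{in an open subset of }\mathbb R^{d}.\tag{S}$$
Throughout, $H\in C^3$ and $H_{pp}>0$. A *solution* is a viscosity solution that is locally semiconcave with linear modulus. Semiconcavity is automatic under the usual Tonelli hypotheses [CS].

For (E), write $X=(t,x)$, $P=(q,p)$ and $F(X,P,r)=q+H(t,x,p,r)$. The function $F(X,\cdot,u(X))$ has a unique minimizer $P^\#(X)=(q^\#,p^\#)$ on the superdifferential $D^+u(X)$. Define the *energy gap*
$$R(X)=-F(X,P^\#(X),u(X)).$$
It is nonnegative and upper semicontinuous. It is positive exactly on the set $\operatorname{Sing}(u)$ where $u$ is not differentiable.

A *strict characteristic* is a locally Lipschitz curve satisfying
$$\dot\gamma(t)=H_p\big(t,\gamma(t),p^\#(t,\gamma(t)),u(t,\gamma(t))\big)\quad\text{a.e.}$$
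We regard a solution of (S) as a time-independent solution of (E), so these definitions cover (S). The curves are also called broken characteristics or strict singular characteristics. They are the trajectories of the generalized Hamiltonian gradient flow of [CCHW], whose contact version is the subject of [CHW, CCS].

### 1.2 Previous results

Khanin and Sobolevski [KS16] constructed these curves by vanishing viscosity. Cannarsa, Cheng, Hong and Wang [CCHW] proved global existence and stability. Two basic questions remained.

**Are the curves forward unique?** This is known when $H$ is quadratic in $p$ [Bo, CY]. It is also known for stationary equations in the plane, from noncritical singular points [CC21]. It was argued in [KS10] that the curves always form a unique continuous flow. However, the general question is listed as open in the 2026 survey [CH].

**Do the curves remain singular?** This is known for quadratic Hamiltonians [ACNS, CMS, Al]. For general Tonelli Hamiltonians, the cut locus is forward invariant [CCHW, CCHWe], and the singular times of a strict characteristic issued from a cut point are dense [CCHW]. Invariance of $\operatorname{Sing}(u)$ itself is stated as an open problem in [CCHW]. Global propagation is known along a different family of curves, the intrinsic characteristics [CC17, CCS]. A sequel on strict characteristics of contact type and their propagation is announced in [CCS].

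### 1.3 Results

Let $H=H(p)$ and $u_0\in C_c^\infty(\mathbb R^n)$. Let $u$ and $u^\varepsilon$ solve
$$u_t+H(D_xu)=0,\qquad u^\varepsilon_t+H(D_xu^\varepsilon)=\varepsilon\Delta u^\varepsilon,$$
with initial datum $u_0$. For $0\le s\le t$, let $\Phi^\varepsilon(s,t,x)$ be the flow of $H_p(D_xu^\varepsilon)$ from time $s$ to time $t$.

**Theorem A (classification).** *Let $H\in C^\infty(\mathbb R^n)$ be superlinear with $H_{pp}>0$. The following are equivalent.*

1. *Either $n\le2$, or $H$ is a quadratic polynomial.*
2. *For every $u_0\in C_c^\infty$, strict characteristics of $u$ are forward unique.*
3. *For every $u_0\in C_c^\infty$, $\Phi^\varepsilon$ converges locally uniformly in $(s,t,x)$ as $\varepsilon\to0$.*
4. *For every $u_0\in C_c^\infty$, there is a continuous map $\Phi(s,t,x)$ such that each $\Phi(s,\cdot,x)$ is a strict characteristic starting from $x$ at time $s$.*

Thus in three space dimensions, every non-quadratic Hamiltonian has a smooth initial datum for which no continuous flow of strict characteristics exists.

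**Theorem B (sharp dimension).** *Two strict characteristics of a solution of (E) or (S) that agree at one time agree at all later times, in each of the following cases:*

*(a) $n\le2$ in (E), or $d\le3$ in (S);*

*(b) the dimension is arbitrary, and one of the curves has velocity of locally bounded variation.*

*For every $d\ge4$, there is a $C^\infty$ Tonelli Hamiltonian on $T^*\mathbb T^d$ with a weak KAM solution whose strict characteristics are not forward unique.*

Combined with the existence and stability theorems of [CCHW], part (a) shows that every weak KAM solution on a closed manifold of dimension at most three generates a continuous semiflow.

**Theorem C (singularities persist).** *Let $u$ solve (E) or (S), in any dimension. For each compact subset of its domain there is a constant $C$ such that, along every strict characteristic in that set,*
$$t\mapsto e^{Ct}R(t,\gamma(t))\quad\text{is nondecreasing,}$$
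*and $t\mapsto P^\#(t,\gamma(t))$ is right-continuous. In particular, a strict characteristic issued from a singular point, or from a cut point, is singular at all later times.*

Here a cut point is a point from which no calibrated curve issues forward.

Our construction also applies to normed spaces. Let $\frac12\|\cdot\|^2$ be smooth with positive definite Hessian on $\mathbb R^d\setminus\{0\}$, and let $\mathcal J$ be its differential. A *gradient curve* of a convex function $f$ solves $-\mathcal J(\dot X)\in\partial f(X)$ a.e. Ohta and Sturm [OS] showed that contraction fails for non-Euclidean norms. To our knowledge, uniqueness was open; see [OZ] for the theory and its open problems.

**Theorem D.** *Let $d\ge3$. For such a norm, gradient curves of all convex Lipschitz functions are forward unique if and only if the norm comes from an inner product.*

Our positive results use one more derivative of $H$ than the customary $C^2$. They concern strict characteristics, not all solutions of the convexified inclusion $\dot\gamma\in\operatorname{co}H_p(\gamma,D^+u)$.

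The letters $c,C$ denote positive constants, and $a\asymp b$ means $cb\le a\le Cb$.

## 2. Estimates along one characteristic

Let $u$ solve (E). Along any Lipschitz curve $X(t)=(t,\gamma(t))$, for a.e. $t$,
$$\frac{d}{dt}u(X(t))=Q\cdot\dot X(t)\qquad\text{for all }Q\in D^+u(X(t)).\tag{2.1}$$
This follows by applying the supergradient inequality on both sides of $t$. If also $\dot X=F_P(X,Q,u)$ for some $Q\in D^+u(X)$, then (2.1) and convexity give $Q=P^\#(X)$. Hence
$$\gamma\text{ is a strict characteristic}\iff \dot X\in F_P(X,D^+u(X),u(X))\ \text{ a.e.}\tag{2.2}$$

We use a standard local representation.

**Lemma 2.1.** *On a small ball around any point, $u$ is the minimum of a family of classical solutions that is bounded in $C^3$ and compact in $C^1$.*

*Proof.* Let the point be $(t_0,x_0)$, and put $t_1=t_0-\delta$. On a fixed closed ball $B$ around $x_0$, the function $u(t_1,\cdot)$ is the minimum of the paraboloids
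$$u(t_1,y)+p\cdot(x-y)+C|x-y|^2,\qquad y\in B,\quad p\in D_x^+u(t_1,y).$$
They form a compact family, bounded independently of $\delta$. For small $\delta$, the method of characteristics gives solutions with these data on $[t_1,t_1+2\delta]\times B$, with uniform $C^3$ bounds.

Their minimum is semiconcave and solves (E) wherever it is differentiable, so it is a viscosity solution. By comparison in a cone of dependence, it equals $u$ near $(t_0,x_0)$. ∎

In such a ball, $D^+u(X)$ is the convex hull of the gradients of the members that touch $u$ at $X$ [CS, §3.4].

For the rest of this section, $X(t)=(t,\gamma(t))$ is a strict characteristic in this ball. Write
$$P(t)=(q(t),p(t))=P^\#(X(t)),\qquad R(t)=R(X(t)),\qquad \rho(t)=\sqrt{R(t)},$$
and $V(t)=F_P(X(t),P(t),u(X(t)))$. Constants depend only on $H$, $u$ and the ball.

### 2.1 A barrier

Fix a time $s$, and let $P,V,\rho$ denote the values at $s$. By Carathéodory's theorem,
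$$P=\sum_\alpha\lambda_\alpha P_\alpha,\qquad P_\alpha=D\phi_\alpha(X(s)).$$
This is a convex combination of at most $n+2$ terms with $\lambda_\alpha>0$, and each $\phi_\alpha\ge u$ is a classical solution touching $u$ at $X(s)$.

Minimality of $P$ gives $(P_\alpha-P)\cdot V\ge0$. These numbers have weighted mean zero, so they all vanish. Since $F$ vanishes at $P_\alpha$ and $V$ has first component $1$, Taylor's formula gives
$$(P_\alpha-P)\cdot V=0,\qquad |P_\alpha-P|\asymp\rho.\tag{2.3}$$

Set
$$\Psi=\sum_\alpha\lambda_\alpha\phi_\alpha\ge u,\qquad G(X)=-F(X,D\Psi(X),\Psi(X)).$$
Then $G$ is bounded in $C^2$. We claim that, at $X(s)$,
$$G=\rho^2,\qquad DG=O(\rho),\qquad DG\cdot V=O(\rho^2).\tag{2.4}$$

To see this, put $Y(Q)=F_X+F_rQ$, with the derivatives evaluated at $(X(s),Q,u(X(s)))$. Let $V_\alpha$ be the value of $F_P$ at $P_\alpha$, and let $S_\alpha=D^2\phi_\alpha(X(s))$. Differentiating the equation for $\phi_\alpha$ gives $S_\alpha V_\alpha=-Y(P_\alpha)$. Therefore
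$$S_\alpha V=-Y(P)+O(\rho)\tag{2.5}$$
and
$$-DG=\sum_\alpha\lambda_\alpha\big(Y(P)-Y(P_\alpha)\big)+\sum_\alpha\lambda_\alpha S_\alpha(V-V_\alpha).$$
Because $P$ is the mean of the $P_\alpha$, the first sum is $O(\rho^2)$, and so is $\sum\lambda_\alpha(V-V_\alpha)$. The second sum is $O(\rho)$. By (2.5) and the symmetry of $S_\alpha$, its product with $V$ is
$$-Y(P)\cdot\sum_\alpha\lambda_\alpha(V-V_\alpha)+O(\rho^2)=O(\rho^2).$$
This proves (2.4).

Let $\beta(t)=(\Psi-u)(X(t))$. Then $\beta\ge0$ and $\beta(s)=0$. By (2.1), $\dot\beta=(D\Psi-P(t))\cdot V(t)$ a.e. Taylor's formula now gives
$$\dot\beta(t)=R(t)-G(X(t))-B(t)+O(\beta(t)),\qquad B(t)\asymp|D_x\Psi(X(t))-p(t)|^2.\tag{2.6}$$

### 2.2 Proof of Theorem C

Tracking the minimal energy goes back to the quadratic case [ACNS, CMS]. The cancellation in (2.4) makes it possible for general $H$.

Since $\beta$ and $G\circ X$ are Lipschitz, (2.6) gives, for all $s<t$,
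$$\int_s^t(R(r)-R(s))\,dr\ge-C(t-s)^2.$$
Put $\tilde R=R+2Ct$, and let $f$ be a primitive of $\tilde R$. Then
$$f(t)\ge f(s)+\tilde R(s)(t-s)\qquad(s<t).$$
Thus $s\mapsto(f(t)-f(s))/(t-s)$ has nonnegative derivative a.e. on $\{s<t\}$, so $f$ is convex.

The last display gives $\tilde R\le f'_+$ everywhere. Upper semicontinuity of $\tilde R$ gives the reverse inequality. Hence $\tilde R=f'_+$ is nondecreasing and right-continuous. Monotonicity extends to a right endpoint by upper semicontinuity.

Every limit point of $P(t)$ as $t\downarrow s$ lies in $D^+u(X(s))$ and has energy $-R(s)$. It therefore equals $P(s)$. So $P$ is right-continuous, the right derivative of $X$ at $s$ is $V(s)$, and $\beta(t)=o(t-s)$ as $t\downarrow s$.

Using (2.4) in (2.6), we obtain the sharper inequality
$$0\le\int_s^t\big[R(r)-R(s)+CR(s)(r-s)\big]\,dr+o((t-s)^2).$$
Hence $R'\ge-CR$ wherever $R$ is differentiable. The singular part of its distributional derivative is nonnegative, because $\tilde R$ is monotone. So $e^{Ct}R(t)$ is nondecreasing. A finite covering gives the statement on compact sets.

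If $R(t)=0$, it follows that $R=0$ at all earlier times. By (2.1), $\frac d{dt}u(X)=L-R$, where $L$ is the Lagrangian along the curve. The curve is therefore calibrated up to time $t$, and it cannot have started from a singular point or a cut point. ∎

### 2.3 Oscillation of the momentum

By Theorem C, for a large constant $C_1$ the function $\mu(t)=\rho(t)+C_1t$ satisfies
$$|\rho(t)-\rho(s)|+|t-s|\le\mu(t)-\mu(s)\qquad(s<t).$$

**Lemma 2.2.** *Let $J=[a,a+\tau]$ and $m=\mu(a+2\tau)-\mu(a)$. Fix $s\in J$ and put $\Theta=m(\rho(s)+m)$.*

*(i) For $t\in J$, we have $|p(t)-p(s)|^2\le C\Theta$.*

*(ii) There is a covector $N$ with $P(s)\pm N\in D^+u(X(s))$, $N\cdot V(s)=0$ and $|N|\asymp\rho(s)$, such that*
$$|N\cdot(X(t)-X(s))|\le C\tau\Theta\qquad(t\in J).$$

*Proof.* Use the barrier at $s$. By (2.4) and $\tau\le m$, both $R(t)$ and $G(X(t))$ equal $R(s)+O(\Theta)$ on $[a,a+2\tau]$. Hence
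$$\dot\beta=-B+O(\Theta+\beta).\tag{2.7}$$
Gronwall's inequality and $\beta\ge0$ give $\int_s^{a+2\tau}B\le C\tau\Theta$. Since $D_x\Psi(X(t))=p(s)+O(\tau)$,
$$\int_{a+\tau}^{a+2\tau}|p(t)-p(s)|^2\,dt\le C\tau\Theta.$$
The same holds for every other point of $J$ in place of $s$, with $\Theta$ changed by at most a factor of $2$. The triangle inequality gives (i).

It follows that $B\le C\Theta$ on $J$. Then (2.7) gives $\beta\le C\tau\Theta$ on all of $J$.

Choose $\alpha$ with $\lambda_\alpha\ge1/(n+2)$, and set $N=\lambda_\alpha(P_\alpha-P(s))$. Both $P(s)\pm N$ are convex combinations of the active gradients. By (2.3), $N\cdot V(s)=0$ and $|N|\asymp\rho(s)$.

Since $0\le\lambda_\alpha(\phi_\alpha-u)\le\Psi-u$, we have $|(\phi_\alpha-\Psi)(X(t))|\le C\tau\Theta$ on $J$. By (i) and (2.5),
$$X(t)-X(s)=(t-s)V(s)+O\big(\tau(\rho(s)+m)\big),\qquad D^2(\phi_\alpha-\Psi)(X(s))\,V(s)=O(\rho(s)).$$
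So in the Taylor expansion of $\phi_\alpha-\Psi$ at $X(s)$, the quadratic term and the remainder are $O(\tau^2(\rho(s)+m))=O(\tau\Theta)$. The linear term obeys the same bound, which is (ii). ∎

## 3. Uniqueness: proof of Theorem B(a) and (b)

The main point is to control the oscillation of the velocity. Lemma 2.2 controls it in a direction normal to the shock. A second characteristic controls it in the direction of the separation between the curves. In case (a), these two directions suffice.

### 3.1 Reductions

A solution of (E) also solves the stationary equation $e^{F}-1=0$ in dimension $n+1$. This Hamiltonian has positive definite Hessian in $P$. Its strict characteristics are the graphs of those of (E), reparametrized by $d\sigma=e^{R}dt$. By Theorem C, this preserves bounded variation of the velocity.

So it suffices to treat a stationary equation, which we now write as $F(X,Du,u)=0$ with $X\in\mathbb R^d$ and $F_{PP}>0$. We must show that two strict characteristics $X_1,X_2$ from a point $X_0$ agree for a short time. Let $P_0=P^\#(X_0)$.

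Suppose first that $F_P(X_0,P_0,u(X_0))=0$. Along either curve, strong convexity gives
$$(P-P_0)\cdot\dot X\ge c|\dot X|^2-C|X-X_0|^2.$$
By (2.1) and semiconcavity, the integral of the left side over $[0,\sigma]$ is at most $C|X(\sigma)-X_0|^2$. Hence $c\int_0^\sigma|\dot X|^2\le C\sigma\int_0^\sigma|\dot X|^2$. Both curves are therefore constant for a short time.

Otherwise, choose linear coordinates $X=(t,x)\in\mathbb R\times\mathbb R^{d-1}$ and $P=(q,p)$ in which $F_q>0$ at the initial point. By right-continuity of the momenta, both curves are initially graphs $X_i(t)=(t,x_i(t))$. It suffices to show that $z=x_2-x_1$ vanishes, since the original parameter is recovered from $d\sigma=dt/F_q$.

Suppose not. Move the origin to the left endpoint of a component of $\{z\ne0\}$. Then
$$z(0)=0,\qquad z\ne0\ \text{ on }(0,T].$$
Let $P_i=(q_i,p_i)$, $R_i$, $\rho_i$ and $\mu_i$ be the quantities of Section 2, now as functions of $t$. Put $\mu=\mu_1+\mu_2+t$. In case (b) we may assume that $P_1$ has bounded variation, and we add its variation function to $\mu$.

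Near the initial values, solve $F(X,(q,p),r)=-R$ as $q=-h(X,r,R,p)$. Then $h\in C^3$, $h_{pp}>0$, and
$$v_i:=\dot x_i=h_p(X_i,u(X_i),R_i,p_i).$$
Put $A(t)=h_{pp}(X_1,u(X_1),R_1,p_1)$ and $w=p_2-p_1$. After a linear change of $x$, we have $A(0)=I$. Moreover,
$$\dot z=Aw+O\big(|w|^2+|R_1-R_2|+|z|\big).\tag{3.1}$$

We will choose $M$ large, then $\epsilon$ with $M\epsilon$ small, and then $T$ small. The constants $c,C$ do not depend on these choices. By right-continuity, for small $T$:

- $|w|+|\dot z|\le\epsilon$ on $[0,T]$;
- the arguments of $h$ stay in a ball on which $|h_{pp}-I|\le\epsilon$;
- $F_q$ varies along the curves by a factor of at most $3/2$.

The last property makes Lemma 2.2 valid in the parameter $t$ if we take $m=\mu(a+3\tau)-\mu(a)$. Its part (i) bounds the full momentum $P_i$.

Define
$$\Gamma_{ij}(s,t)=u(X_i(s))+P_i(s)\cdot(X_j(t)-X_i(s))-u(X_j(t)).$$
Semiconcavity gives $\Gamma_{ij}(s,t)\ge-C_0|X_j(t)-X_i(s)|^2$. Put
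$$g=-w\cdot z+2C_0|z|^2\ge0.$$
Since $\Gamma_{12}(t,t)+\Gamma_{21}(t,t)=-w\cdot z$,
$$0\le\Gamma_{ij}(t,t)+C_0|z(t)|^2\le g(t)\qquad(i\ne j).\tag{3.2}$$

### 3.2 A partition adapted to the separation

Set $t_0=T/2$ and $t_{k+1}=t_k-M|z(t_k)|$. Since $0<|z(t)|\le\epsilon t$, these times decrease to $0$. Put
$$I_k=[t_{k+1},t_k],\qquad K_k=\int_{I_k}\frac{g}{|z|^2}\,dt.$$
Consecutive intervals have length ratio $1+O(M\epsilon)$.

Fix $k\ge1$, and write
$$J=I_k\cup I_{k-1}=[a,a+\tau],\qquad \zeta=|z(t_k)|,\qquad \omega=z(t_k)/\zeta,$$
$$m=m_k=\mu(a+3\tau)-\mu(a),\qquad \mathcal E_k=Mm_k+\frac{K_k+K_{k-1}}M.$$
Then $\tau\asymp M\zeta$, and $|z/\zeta-\omega|\le CM\epsilon$ on $[a,a+3\tau]$. These enlarged intervals have bounded overlap, so $\sum m_k<\infty$.

For $s,t\in[a,a+3\tau]$, formula (2.1) and Taylor's formula give
$$\partial_t\Gamma_{ij}(s,t)=\frac{R_j(t)-R_i(s)-B_{ij}(s,t)}{F_q}+O(\tau),\qquad B_{ij}\asymp|P_i(s)-P_j(t)|^2.\tag{3.3}$$
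Here $F_q\asymp1$ is evaluated on curve $j$ at time $t$.

**Step 1. For $s\in J$,**
$$|R_1(s)-R_2(s)|+|w(s)|^2\le C\big(g(s)/\tau+m\big).\tag{3.4}$$

Take any pair $(i,j)$ with $R_i(s)\ge R_j(s)$. Integrate (3.3) over $[s,s+\tau]$, using $\Gamma_{ij}(s,s)\le g(s)$ and $\Gamma_{ij}(s,s+\tau)\ge-C\tau^2$. This gives
$$\tau\big(R_i(s)-R_j(s)\big)+\int_s^{s+\tau}|P_i(s)-P_j(t)|^2\,dt\le C\big(g(s)+\tau m\big).$$
Apply this to such a pair with $i\ne j$, and also to the pair $(j,j)$. The triangle inequality gives (3.4).

**Step 2. We have**
$$\frac1{\tau^2}\iint_{J\times J}|A(t)-A(s)|\,ds\,dt\le C\mathcal E_k.\tag{3.5}$$

In case (b) the integrand is at most $Cm$, and (3.5) follows. So assume $d\le3$, and drop the index $1$ from $p_1,v_1,\rho_1$.

By (3.3) and Lemma 2.2(i), $\Gamma_{11}(s,t)\le C\tau m$ for $s,t\in J$. The identity
$$\Gamma_{12}(s,t)=\Gamma_{11}(s,t)+\Gamma_{12}(t,t)+(p(s)-p(t))\cdot z(t)$$
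therefore yields
$$(p(t)-p(s))\cdot z(t)\le g(t)+C\tau m.$$
The same holds with $s$ and $t$ exchanged. We also have
$$|v(t)-v(s)-(p(t)-p(s))|\le\epsilon|p(t)-p(s)|+Cm.\tag{3.6}$$
Together these give
$$|(v(t)-v(s))\cdot\omega|\le\frac{g(s)+g(t)}\zeta+CMm+CM\epsilon|v(t)-v(s)|.\tag{3.7}$$

Let bars denote averages over $J$, and put $f(s)=|v(s)-\bar v|$. We claim that
$$f(s)\le C\Big(|(v(s)-\bar v)\cdot\omega|+m+\frac{g(s)}\zeta\Big).\tag{3.8}$$
This is trivial if $d=2$, so let $d=3$. Lemma 2.2(i) gives $f(s)\le C(\rho(s)+m)$. We may thus assume $\rho(s)>m$.

Let $N=(N_0,\nu)$ be given by Lemma 2.2(ii). Since $N\cdot(1,v(s))=0$, we have $|\nu|\asymp\rho(s)$. Applying that lemma at both endpoints of $J$ gives
$$|\nu\cdot(v(s)-\bar v)|\le Cm|\nu|.$$
If $|\nu\cdot\omega|\le|\nu|/2$, then $\nu/|\nu|$ and $\omega$ form a uniformly nondegenerate basis of $\mathbb R^2$, and (3.8) follows. This is the only use of the dimension.

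If $|\nu\cdot\omega|>|\nu|/2$, apply the semiconcavity inequality for the supergradients $P_1(s)\pm N$ at the point $X_2(s)$. By (3.2), it gives $|\nu\cdot z(s)|\le g(s)$. Hence $\rho(s)\le Cg(s)/\zeta$, and (3.8) follows again.

Average (3.7) in $t$, insert the result in (3.8), and average in $s$:
$$\bar f\le C\big(Mm+\bar g/\zeta\big)+CM\epsilon\bar f.$$
Since $M\epsilon$ is small and $\bar g/\zeta\le C(K_k+K_{k-1})/M$, we get $\bar f\le C\mathcal E_k$. By (3.6), $|A(t)-A(s)|\le C(|v(t)-v(s)|+m)$. This proves (3.5).

**Step 3. Summation.**

Let $A_k$ be the average of $A$ over $I_k$, and put $\|y\|_k^2=\langle A_k^{-1}y,y\rangle$. By (3.1), a.e. on $I_k$,
$$\frac d{dt}\log\|z\|_k\le-c\frac g{|z|^2}+C+\frac C\zeta\Big(\epsilon|A-A_k|+|w|^2+|R_1-R_2|\Big).$$
By (3.4) and (3.5), the integral of the right side over $I_k$ is at most $-cK_k+C\mathcal E_k$. Estimate (3.5) also gives $|A_k-A_{k-1}|\le C\mathcal E_k$. Therefore
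$$\log\|z(t_k)\|_{k-1}-\log\|z(t_{k+1})\|_k\le-cK_k+\frac CM(K_k+K_{k-1})+CMm_k.$$
Choose $M\ge2C/c$ and sum over $1\le k\le l$. The right side is bounded above independently of $l$. The left side telescopes and tends to $+\infty$, because $z(t_l)\to0$. This contradiction proves (a) and (b). ∎

## 4. The branching construction

Let $\mathcal H$ be smooth near $P_*=(q_*,p_*)\in\mathbb R\times\mathbb R^2$, with $\mathcal H_q>0$. Put $E_*=\mathcal H(P_*)$. Write the level surface $\{\mathcal H=E\}$ as $q=-h(E,p)$, so that $h_E<0$. We use $(E,p)$ as coordinates for $P$. Put
$$W(P)=\mathcal H_P/\mathcal H_q=(1,v(P)),\qquad v(P)=h_p(E,p).$$
Assume that $h_{pp}>0$ and that, at $(E_*,p_*)$,
$$\Lambda(e):=\frac{h_{ppp}(e,e,e)}{h_{pp}(e,e)}\quad\text{is not a linear function of }e\in\mathbb R^2\setminus\{0\}.\tag{4.1}$$

Condition (4.1) says that the trace-free part of $h_{ppp}$ with respect to $h_{pp}$ is nonzero. Up to a nonzero factor, this is the cubic form of the level surface in affine differential geometry. We will verify (4.1) using the following classical result [NS, Chapter II].

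**Maschke–Pick–Berwald theorem.** *A connected smooth surface in $\mathbb R^3$ with definite second fundamental form and identically vanishing cubic form lies in a quadric.*

**Proposition 4.1.** *Assume (4.1), and let $U$ be a neighborhood of $P_*$. There exist $\bar c\in C^\infty(\mathbb R^3)$, $\delta>0$, Lipschitz curves $X_i(t)=(t,x_i(t))$ on $[0,\delta]$, and maps $Q_i:(0,\delta]\to U$, for $i=1,2$, such that:*

- *$X_1(0)=X_2(0)=0$ and $X_1(\delta)\ne X_2(\delta)$;*
- *$Q_i$ is piecewise smooth on each $[s,\delta]$ with $s>0$, and $\dot X_i=W(Q_i)$ a.e.;*
- *$Q_i(t)$ minimizes $P\mapsto P\cdot X_i(t)+\bar c(P)$ over $\mathbb R^3$.*

We construct the curves backward in time, through a sequence of momentum jumps. Very small oscillations of the momentum rotate the separation $z$ while almost preserving its length. A jump of size $r$ perpendicular to $z$ leaves $z$ unchanged. It costs energy of order $r^2$, but changes the metric $h_{pp}$ at order $r$.

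By (4.1), going around a suitable triangle of size $r$ multiplies the separation by at most $1-cr$. Triangles with $\sum r=\infty$ and $\sum r^2<\infty$ then bring the two curves together at finite energy cost.

### 4.1 Steering the separation

For $P=(E,p)$ and $P'=(E',p')$ near $P_*$,
$$(P'-P)\cdot W(P)=\big[h(E,p')-h(E',p')\big]+O(|p'-p|^2).$$
So there is a constant $K_0$ such that
$$E'-E\ge K_0|p'-p|^2\implies (P'-P)\cdot W(P)\asymp(P'-P)\cdot W(P')\asymp E'-E.\tag{4.2}$$

Starting from $P_0=P_*$ and $z_0\in\mathbb R^2\setminus\{0\}$, consider the recursion
$$z_{k+1}=z_k+\frac{(p_{k+1}-p_k)\cdot z_k}{a_k}\big(v(P_{k+1})-v(P_k)\big)+\theta_k,\qquad|\theta_k|\le a_k|z_k|,\tag{4.3}$$
where $a_k=(P_{k+1}-P_k)\cdot W(P_k)$.

**Lemma 4.2.** *There is a rule for choosing $P_{k+1}$ from $P_0,z_0,\dots,P_k,z_k$ such that, whatever the errors $\theta_k$, all $P_k$ lie in a prescribed small ball around $P_*$, and for $j<k$,*
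$$|P_k-P_j|\le C(j+1)^{-1/7},\tag{4.4}$$
$$(P_k-P_j)\cdot W(P_j)\ge c(j+1)^{-3},\qquad(P_k-P_j)\cdot W(P_k)\ge c(j+1)^{-3},\tag{4.5}$$
$$0<|z_k|\le C|z_0|\exp(-ck^{1/7}).\tag{4.6}$$
*The constants do not depend on $z_0$ or on the errors. Each estimate holds as soon as the terms in it have been defined.*

*Proof.* The function $\Lambda$ is odd and homogeneous of degree one, but not linear. So there are nonzero vectors $e_0,e_1,e_2$ with
$$e_0+e_1+e_2=0,\qquad\Lambda(e_0)+\Lambda(e_1)+\Lambda(e_2)<0.$$
At every step we set
$$E_{k+1}=E_k+K|p_{k+1}-p_k|^2.$$
The constant $K\ge K_0$ is fixed below and depends only on $K_0$ and the $e_i$. By (4.2), $a_k\asymp|p_{k+1}-p_k|^2$.

We group the steps into cycles $m=m_0,m_0+1,\dots$, with $m_0$ large, and put $r=m^{-2/3}$. Each cycle starts and ends at $p=p_*$ and has three legs. Leg $i$ moves $p$ from its current value $b$ to $b+re_i$. It consists of a turn followed by a jump.

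*The turn.* Let $A=h_{pp}(E,b)$ at the start of the leg. Measure lengths $\|\cdot\|$ and angles using the inner product $\langle A^{-1}\cdot,\cdot\rangle$. Given the current $z$, let $\omega=z/\|z\|$, let $\omega'$ be its rotation by $+\pi/2$, and put
$$\nu=A^{-1}(\omega'+r^2\omega).$$
An *excursion* consists of the two steps $b\to b+r^2\nu\to b$.

Suppose that $E$ has increased by at most $r^{3/2}$ during the leg. The increments of $v$ in these two steps are then $\pm r^2(\omega'+O(r^{3/2}))$. Each step therefore acts by
$$y\mapsto y+\sigma\,(\nu\cdot y)\big(\omega'+O(r^{3/2})\big)+O(r^4|y|),\qquad\sigma=r^4/a_k\asymp1.$$
Since $\nu\cdot z=r^2\|z\|$ and $\nu\cdot\omega'=1$, the whole excursion sends $z$ to
$$z+\sigma'r^2\|z\|\omega'+O(r^{7/2}|z|),\qquad\sigma'\asymp1.$$
It rotates $z$ positively through an angle in $[c_1r^2,C_1r^2]$, and multiplies $\|z\|$ by $1+O(r^{7/2})$.

Repeat excursions until $z$ is within angle $C_1r^2$ of the line $\{y:e_i\cdot y=0\}$. This takes $O(r^{-2})$ excursions. They increase $E$ by $O(r^2)$, so our supposition remains valid. In total, $\|z\|$ changes by a factor $1+O(r^{3/2})$.

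*The jump.* Now take the single step $b\to b+re_i$. Here $a_k\asymp r^2$, the increment of $v$ is $O(r)$, and $e_i\cdot z=O(r^2|z|)$. By (4.3), $z$ changes by $O(r^2|z|)$.

*The effect of a cycle.* Each cycle increases $E$ by $O(m^{-4/3})$. Hence $|P_k-P_*|\le Cm_0^{-1/3}$ throughout. Consider
$$\mathcal N=h_{pp}(E,p)(z^\perp,z^\perp)=\det(h_{pp})\,\langle h_{pp}^{-1}z,z\rangle\asymp|z|^2,$$
where $z^\perp$ is the Euclidean rotation of $z$ by $\pi/2$.

A turn changes $\log\mathcal N$ by $O(r^{3/2})$. At the jump, $z^\perp$ is within angle $O(r^2)$ of $\pm e_i$. So the jump changes $\log\mathcal N$ by
$$r\Lambda(e_i)+O(r^2+r|E-E_*|).$$
For large $m_0$, cycle $m$ thus decreases $\log\mathcal N$ by at least $cm^{-2/3}$. Consequently $0<|z|\le C|z_0|\exp(-cm^{1/3})$ throughout cycle $m$.

*Choice of $K$.* For $j<k$, we claim that
$$|p_k-p_j|\le C_2\max_{j\le l<k}|p_{l+1}-p_l|,$$
with $C_2\ge2$ depending only on the $e_i$. If no jump occurs between $j$ and $k$, all these steps are parts of excursions from one point $b$, and the constant $2$ works.

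Otherwise, the first jump belongs to the same cycle as step $j$, and has size at least $r\min|e_i|$. All $p_l$ with $l\ge j$ lie within $r(1+\max|e_i|)$ of $p_*$. This proves the claim. With $K=K_0C_2^2$, the hypothesis of (4.2) holds for every pair $P_j,P_k$.

*Counting.* Cycle $m$ has between $3$ and $Cm^{4/3}$ steps. So if step $j$ lies in cycle $m$, then $c(j+1)^{3/7}\le m\le j+m_0$. For $k>j$ we have
$$|P_k-P_j|\le Cm^{-1/3},\qquad E_k-E_j\ge cm^{-8/3}.$$
These estimates, (4.2), and the bound for $|z|$ give (4.4)–(4.6). ∎

### 4.2 Proof of Proposition 4.1

**Step 1. The curves.** Put
$$t_k=\delta\exp(-k^{1/8}),\qquad\eta_k=\sqrt{t_k}.$$
We choose $\delta$ small, and then $|z_0|$ small.

We construct inductively points $Y_k$ with first coordinate $t_k$, and concave quadratics
$$\psi_k(X)=\psi_{k-1}(Y_k)+P_k\cdot(X-Y_k)-\frac{|X-Y_k|^2}{2\eta_k},\qquad\psi_{-1}=0.$$
We also construct two solutions $\alpha_k,\beta_k$ of $\dot x=v(D\psi_k(t,x))$ on $[0,2t_k]$, satisfying
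$$Y_k=(t_k,\alpha_k(t_k)),\qquad z_k=\beta_k(t_{k+1})-\alpha_k(t_{k+1}).$$

Their graphs will stay within $O(t_k)$ of $Y_k$. In that region $D\psi_k=P_k+O(\eta_k)$, and the vector field has Lipschitz constant $O(1/\eta_k)$. Since $t_k/\eta_k=\eta_k$, the vector $\beta_k-\alpha_k$ changes by a relative amount $O(\eta_k)$ over $[0,2t_k]$.

Start with $Y_0=(t_0,0)$. This point and $z_0$ determine $\alpha_0$ and $\beta_0$. Given stage $k$, put $Y_{k+1}=(t_{k+1},\alpha_k(t_{k+1}))$ and choose $P_{k+1}$ by Lemma 4.2. This determines $\psi_{k+1}$ and $\alpha_{k+1}$.

To define $\beta_{k+1}$, consider $d(s)=(\psi_{k+1}-\psi_k)(s,\beta_k(s))$. We have
$$d(t_{k+1})=(p_{k+1}-p_k)\cdot z_k+O(\eta_k|z_k|),\qquad d'(s)=a_k+O(\eta_k).$$
By (4.5), $\eta_k/a_k^3\le C\sqrt\delta$. By (4.5) and (4.6), for small $|z_0|$ the quantity $|z_k|/a_k$ is an arbitrarily small fraction of both $t_k-t_{k+1}$ and $t_{k+1}-t_{k+2}$, uniformly in $k$. Here we use $1/7>1/8$.

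Hence $d$ has a zero $s_{k+1}$ with
$$s_{k+1}-t_{k+1}=-\frac{(p_{k+1}-p_k)\cdot z_k}{a_k}+O\Big(\frac{\eta_k|z_k|}{a_k^2}\Big),$$
and $|s_{k+1}-t_{k+1}|$ is less than a third of each of those two gaps.

Let $\beta_{k+1}$ be the solution with $\beta_{k+1}(s_{k+1})=\beta_k(s_{k+1})$. Then
$$(\beta_{k+1}-\alpha_{k+1})(t_{k+1})=z_k-(s_{k+1}-t_{k+1})\big(v(P_{k+1})-v(P_k)+O(\eta_k)\big).$$
Following these solutions back to $t_{k+2}$ gives (4.3) with $|\theta_k|\le C\eta_ka_k^{-2}|z_k|$. For small $\delta$ this is at most $a_k|z_k|$, so the induction continues.

Put $s_0=t_0=\delta$. Define $x_1=\alpha_k$ on $[t_{k+1},t_k]$ and $x_2=\beta_k$ on $[s_{k+1},s_k]$. Call these the $k$-th pieces of the two curves. On the $k$-th piece, set
$$Q_i(t)=D\psi_k(X_i(t)),\qquad\varphi_i(t)=\psi_k(X_i(t)),$$
using either adjacent piece at a junction.

The functions $X_i$ and $\varphi_i$ are continuous at the junctions. They are Lipschitz, and $\dot\varphi_i=Q_i\cdot W(Q_i)$. On the $k$-th pieces, $(X_i,\varphi_i)$ is within $O(t_k)$ of $(Y_k,\psi_k(Y_k))$. So the two pairs have the same limit as $t\downarrow0$.

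After a translation and the subtraction of a constant, $X_i(0)=0$ and $\varphi_i(0)=0$. Then $|Y_k|+|\psi_k(Y_k)|\le Ct_k$. Finally, $X_1(\delta)\ne X_2(\delta)$, because $\alpha_0$ and $\beta_0$ are distinct solutions of one smooth differential equation.

**Step 2. Supporting inequalities.** Let $P_\infty=\lim P_k$ and $B_k=B(P_k,\varrho(k+1)^{-3})$. For small $\varrho$, independent of $\delta$, we have $B_k\subset U$, and (4.5) implies
$$(Q'-Q)\cdot W(Q)>0,\quad(Q'-Q)\cdot W(Q')>0\qquad(Q\in B_j,\ Q'\in B_k,\ j<k).\tag{4.7}$$
In particular, the balls are disjoint. The same inequalities hold when $Q\in B_j$ and $|Q'-P_\infty|\le\varrho(j+1)^{-3}$. For small $\delta$, on the $k$-th piece $Q_i(t)$ lies in the concentric ball $\frac12B_k$.

Define
$$c_*(P)=\max_{i=1,2}\ \max_{0\le t\le\delta}\big[\varphi_i(t)-P\cdot X_i(t)\big]\ge0,$$
$$c_k(P)=\max_X\big[\psi_k(X)-P\cdot X\big]=\psi_k(Y_k)-P\cdot Y_k+\tfrac12\eta_k|P-P_k|^2.$$
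The derivative of $\varphi_i-P\cdot X_i$ is $(Q_i-P)\cdot W(Q_i)$. If $P\in B_k$, then by (4.7) this derivative is positive before the $k$-th piece and negative after it. The maximum is therefore attained on that piece, and
$$c_*\le c_k\quad\text{on }B_k.\tag{4.8}$$

If $|P-P_\infty|\le\varrho(k+1)^{-3}$, the derivative is negative on pieces $0,\dots,k$, so $c_*(P)\le Ct_k$. Hence $c_*(P)=O(|P-P_\infty|^N)$ near $P_\infty$, for every $N$.

**Step 3. Smoothness.** Take a dyadic partition of unity $(\vartheta_l)_{l\in\mathbb Z}$ on $\mathbb R^3\setminus\{P_\infty\}$, and set
$$f=\sum_l\vartheta_l\sup_{\operatorname{supp}\vartheta_l}c_*,\qquad f(P_\infty)=0.$$
Then $f\in C^\infty$, $f\ge c_*$, and all derivatives of $f$ vanish at $P_\infty$.

Let $\chi_k\in C_c^\infty(B_k;[0,1])$ be rescalings of a fixed cutoff, equal to $1$ on $\frac12B_k$. Put
$$\bar c=f+\sum_k\chi_k(c_k-f).$$
Derivatives of $\chi_k$ grow polynomially in $k$. On $B_k$, every $C^N$ norm of $c_k$ is $O(\eta_k)$. By (4.4), every $C^N$ norm of $f$ on $B_k$ decays faster than all powers of $k$. So the series converges in every $C^N$, and $\bar c$ is smooth.

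By (4.8), $\bar c\ge c_*$. That is,
$$P\cdot X_i(t)+\bar c(P)\ge\varphi_i(t)\qquad\text{for all }P.$$
Equality holds at $P=Q_i(t)=D\psi_k(X_i(t))$, because $\bar c=c_k$ there. ∎

## 5. Consequences of the construction

### 5.1 Branching from smooth initial data

**Proposition 5.1.** *Let $H$ be as in Theorem A, with $n\ge3$ and $H$ not quadratic. For some $u_0\in C_c^\infty$ and $T,\delta>0$, there are strict characteristics $\gamma_1,\gamma_2$ on $[T,T+\delta]$ with*
$$\gamma_1(T)=\gamma_2(T),\qquad\gamma_1(T+\delta)\ne\gamma_2(T+\delta).$$
*Their velocities have bounded variation on $[s,T+\delta]$ for every $s>T$.*

*Proof.* The Lagrangian $L=H^*$ is not quadratic on some affine two-plane. After a Galilean transformation and a linear change of $x$, this plane is $\mathbb R^2\times\{0\}$. Write $p=(p',p'')\in\mathbb R^2\times\mathbb R^{n-2}$, and put
$$\bar H(p')=\min_{p''}H(p',p'')=H(p',\pi(p')).$$
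This is the conjugate of $L(\cdot,0)$. It is smooth, superlinear and non-quadratic, and has positive definite Hessian. Moreover, $H_p(p',\pi(p'))=(D\bar H(p'),0)$.

The graph of $\bar H$ does not lie in a quadric. Otherwise it would be an elliptic paraboloid or one sheet of a two-sheeted hyperboloid. Superlinearity leaves only a paraboloid with vertical axis, and then $\bar H$ would be quadratic.

By the Maschke–Pick–Berwald theorem, $\mathcal H(q,p')=q+\bar H(p')$ satisfies (4.1) at some $p_*'$. Choose $q_*$ so that $\mathcal H(P_*)=-1$. Apply Proposition 4.1 with a bounded $U\subset\{\mathcal H<0\}$, and put
$$\gamma_i=(x_i,0),\qquad \hat c(p)=\bar c(-H(p),p').$$

Fix $i$ and $t\in(0,\delta]$, and write $Q_i(t)=(q,p')$. Since $\bar H(p')<-q$, the line through $(p',\pi(p'))$ in the last coordinate direction contains two points $p^\pm$ with $H(p^\pm)=-q$, one on each side. Both minimize
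$$p\mapsto p\cdot\gamma_i(t)-tH(p)+\hat c(p)$$
over $\mathbb R^n$. In particular,
$$\gamma_i(t)=tH_p(p^\pm)-D\hat c(p^\pm).\tag{5.1}$$

Choose $\ell$ so that all these points satisfy $|p^\pm|\le\ell-1$. Define
$$w(t,x)=\min_{|p|\le\ell}\big[p\cdot x-tH(p)+\hat c(p)\big].$$
This is a Lipschitz viscosity solution on $\mathbb R^{1+n}$.

For large $T$, the function $\kappa=\hat c+TH$ has positive definite Hessian on $\{|p|\le\ell\}$. So $w(-T,\cdot)$ is smooth on the open set $O=-D\kappa(\{|p|<\ell\})$. It is also bounded above by $\kappa(0)$. Take $\chi\in C_c^\infty(O;[0,1])$ equal to $1$ on $-D\kappa(\{|p|\le\ell-1\})$, and set
$$u_0=\chi\,w(-T,\cdot)+(1-\chi)\kappa(0).$$
This function is smooth, is constant outside a compact set, and dominates $w(-T,\cdot)$. Let $u$ be the solution with datum $u_0$ at time $-T$. By comparison, $u\ge w$.

Put $y^\pm=-D\kappa(p^\pm)$. Then $u_0(y^\pm)=p^\pm\cdot y^\pm+\kappa(p^\pm)$, and (5.1) gives $\gamma_i(t)=y^\pm+(t+T)H_p(p^\pm)$. Consequently,
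$$u_0(y^\pm)+(t+T)L\Big(\frac{\gamma_i(t)-y^\pm}{t+T}\Big)=w(t,\gamma_i(t))\le u(t,\gamma_i(t)).$$
Thus both $y^\pm$ are minimizers in the Hopf–Lax formula. It follows that $(q,p^\pm)\in D^+u(t,\gamma_i(t))$.

By convexity, $(q,p',\pi(p'))$ also belongs to this superdifferential. Its velocity is $\dot\gamma_i(t)$ for a.e. $t$. By (2.2), both $\gamma_i$ are strict characteristics. Shifting time by $T$ and subtracting $\kappa(0)$ finishes the proof. ∎

### 5.2 Proof of Theorem A

**(1) implies (2).** The solution is smooth for a short time, so only positive times matter. For $n\le2$, apply Theorem B(a). For quadratic $H$, the classical argument applies. The difference $z$ of two strict characteristics satisfies
$$\frac d{dt}\langle H_{pp}^{-1}z,z\rangle=2(p_2-p_1)\cdot z\le C|z|^2,$$
and Gronwall's inequality gives uniqueness.

**(2) implies (3), and (3) implies (4).** We first recall why limits of viscous trajectories are strict characteristics, following the stability argument of [CCHW]; see also [KS16].

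For each direction $e\in\mathbb R^{1+n}$, convexity of $H$ makes $\partial_e^2u^\varepsilon$ a subsolution of the linearized equation. Its initial values are bounded uniformly for $\varepsilon\le1$. By the maximum principle, the $u^\varepsilon$ are uniformly semiconcave in $(t,x)$. They are also uniformly Lipschitz and converge locally uniformly to $u$.

Suppose that viscous trajectories $X^\varepsilon=(t,\gamma^\varepsilon)$ converge uniformly to $X=(t,\gamma)$ on $[a,b]$, with $a>0$. We have
$$\frac d{dt}u^\varepsilon(X^\varepsilon)=L(\dot\gamma^\varepsilon)+F(Du^\varepsilon(X^\varepsilon)).$$
Every limit point of $Du^\varepsilon(X^\varepsilon(t))$ lies in $D^+u(X(t))$. Fatou's lemma and lower semicontinuity of the action give
$$u(X(b))-u(X(a))\ge\int_a^b\big[L(\dot\gamma)-R(X)\big]\,dt.$$
On the other hand, (2.1) and Fenchel's inequality give $\frac d{dt}u(X)\le L(\dot\gamma)-R(X)$, with equality only if $\dot\gamma=H_p(p^\#)$. So $\gamma$ is a strict characteristic. This shows that (3) implies (4).

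The viscous trajectories are uniformly Lipschitz in $t$. Under (2), whenever $\varepsilon_k\to0$ and $(s_k,t_k,x_k)\to(s,t,x)$, the points $\Phi^{\varepsilon_k}(s_k,t_k,x_k)$ must therefore converge to the value at $t$ of the unique strict characteristic from $(s,x)$. This gives (3).

**(4) implies (1).** Suppose that (1) fails, and take the curves of Proposition 5.1. By Theorem B(b), any $\Phi$ as in (4) satisfies
$$\Phi(s,T+\delta,\gamma_i(s))=\gamma_i(T+\delta)\qquad(T<s<T+\delta,\ i=1,2).$$
Letting $s\downarrow T$ contradicts the continuity of $\Phi$. ∎

### 5.3 Weak KAM solutions: end of the proof of Theorem B

Let $n=d-1\ge3$, and take an example from Proposition 5.1. Periodize $u_0$ with a large period. By finite speed of propagation, this does not change $u$ near the two curves. Now $u$ is Lipschitz on $[0,\infty)\times\mathbb T^n$, and is smooth for $0\le t\le\tau$, for some $\tau\in(0,T)$.

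Choose $\ell>\max\{\operatorname{Lip}(u),H(0)\}$. Let $\vartheta\ge0$ be a smooth, convex, superlinear function on $\mathbb R^{1+n}$ that vanishes for $|P|\le\ell$. Then
$$F_0(q,p)=e^{q+H(p)}-1+\vartheta(q,p)$$
is a Tonelli Hamiltonian, and $u$ solves $F_0(Du)=0$. Since $F_0(-\ell,0)<0$, there is $\ell'>\ell$ with $F_0(-\ell',0)=0$.

For large $N$, the function $\tilde u=\min\{u,N-\ell't\}$ is a viscosity solution of $F_0(D\tilde u)=0$. It equals $u$ for $t\le T+\delta+1$. It equals $N-\ell't$ for $t\ge T_1$, for some larger $T_1$.

On the torus $(\mathbb R/(T_1+2)\mathbb Z)\times\mathbb T^n$, choose $\phi$ equal to $\tilde u$ for $\tau/2\le t\le T_1+1$ and smooth outside $\{\tau\le t\le T_1\}$. Let $\chi(t)\in[0,1]$ be a smooth cutoff supported in $(\tau/2,T_1+1)$ and equal to $1$ near $[\tau,T_1]$. Then
$$\mathcal F(X,P)=\chi(t)F_0(P)+(1-\chi(t))\,|P-D\phi(X)|^2$$
is a smooth Tonelli Hamiltonian. The function $\phi$ is a viscosity solution of $\mathcal F(X,D\phi)=0$, hence a weak KAM solution. After reparametrization, the graphs of $\gamma_1$ and $\gamma_2$ are distinct strict characteristics of $\phi$ from the same point. ∎

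### 5.4 Proof of Theorem D

For an inner product norm, uniqueness follows from monotonicity of $\partial f$.

Otherwise the parallelogram law fails, so the norm is non-Euclidean on some three-dimensional subspace $Z$. On $Z^*$, put $\mathcal H=\frac12\|\cdot\|_*^2$. The dual unit sphere is smooth, has definite second fundamental form, and is not an ellipsoid. By the Maschke–Pick–Berwald theorem, (4.1) holds at one of its points, in linear coordinates with $\mathcal H_q>0$.

Apply Proposition 4.1 with $U$ bounded, and set
$$f(X)=-\min_{P\in\overline U}\big[P\cdot X+\bar c(P)\big],\qquad X\in Z.$$
This function is convex and Lipschitz, and $-Q_i(t)\in\partial f(X_i(t))$. Reparametrize the curves by $d\sigma=dt/\mathcal H_q(Q_i)$. Since $\mathcal H_P$ is the inverse of the duality map of $Z$, they become distinct gradient curves of $f$ from $0$.

To pass to $\mathbb R^d$, define
$$\tilde f(X)=\min_{Y\in Z}\big[f(Y)+N\|X-Y\|\big],$$
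with $N$ larger than $\operatorname{Lip}(f)$ and the speeds of both curves. Then $\tilde f$ is convex and Lipschitz, and equals $f$ on $Z$.

A covector of dual norm at most $N$ belongs to $\partial\tilde f(Y)$, for $Y\in Z$, whenever its restriction to $Z$ belongs to $\partial f(Y)$. This applies to $-\mathcal J(\dot X_i)$. So both curves are gradient curves of $\tilde f$. ∎
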